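\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Dq}{\mathrm{D}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Two Ising models on random triangulations and the variance of\\ the number of perfect matchings in cubic planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ising model on random planar triangulations was solved in the 1980s. We solve the model formed by two independent copies on the same triangulation, that is, we compute the second moment of the Ising partition function at every temperature. The number of configurations of size $n$ is given exactly in terms of theta functions. Its subexponential factor is $n^{-5/2}$ except at a single weight $\nu_c\approx1.3554$, the root of $\arctan\sqrt\nu=\pi(\nu-1)/\sqrt{4+\nu-2\nu^2}$, where it is $(n\log n)^{-2}$. This is the behaviour predicted for matter of central charge one. At zero temperature the antiferromagnetic model counts pairs of perfect matchings. We deduce the variance of the number of perfect matchings in random cubic planar maps and in random labelled bridgeless cubic planar graphs, answering a question of Noy, Requil\'e and Ru\'e.
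\end{abstract}

\section{Introduction}

Let $M$ be a rooted cubic planar map with $2n$ vertices. For a colouring $c$ of the vertices of the dual triangulation with two colours, let $m(c)$ be the number of monochromatic edges. Then $m(c)\ge n$, and
$$I_M(\nu)=\tfrac12\sum_c\nu^{m(c)-n}$$
is a polynomial, the normalized Ising partition function. The model is ferromagnetic for $\nu>1$ and antiferromagnetic for $\nu<1$, and $I_M(0)$ is the number of perfect matchings of $M$ \cite{NRR}.

Bridgeless cubic graphs have exponentially many perfect matchings \cite{CS,EKKKN}, and the first two moments of this number are known for random cubic graphs \cite{BM}. Noy, Requil\'e and Ru\'e \cite{NRR} obtained the mean for random cubic \emph{planar} maps and graphs. They left the variance open, since it requires counting maps with two matchings and the known solution of the Ising model gives no access to these.

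The same obstacle is present at all temperatures. The sum $\sum_MI_M(\nu)$ was computed by Kazakov and Boulatov \cite{BK}, and rigorously by Bernardi and Bousquet-M\'elou \cite{BBM}. Its subexponential factor is $n^{-5/2}$, except at $\nu=1+1/\sqrt7$ where it is $n^{-7/3}$ \cite{AMS}. The next case is
$$Q_n(\nu)=\sum_MI_M(\nu)^2,$$
the sum being over rooted cubic planar maps with $2n$ vertices. In physics this is a discretization of two-dimensional gravity coupled to matter of central charge $c=1$, the borderline value at which logarithmic corrections are expected. Models of this kind have been studied through series expansions \cite{BH} and simulations \cite{BFHM}. We know of no earlier exact solution, rigorous or not. Our first result provides one. We write $\sigma_j(N)=\sum_{d\mid N}d^j$.

\begin{theorem}\label{th:exact}
Let $\nu=\tan^2\alpha$ with $0<\alpha<\pi/2$ and $\nu\ne1$. Let $a=a(q)$ be the power series with constant term $\sqrt\nu/(1-\nu)$ that satisfies
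$$a\cot\alpha+\frac{a^2}2+4\sum_{m,k\ge1}q^{mk}\left[(a-2k^2a^3)\sin2m\alpha-3ka^2\cos2m\alpha\right]=\frac{2-\nu}{2(1-\nu)^2},$$
and put
$$z(q)=\frac{(1-\nu)^3a^2}{2\nu^{5/2}}\sum_{m,k\ge1}mk\,q^{mk}\left[(1-k^2a^2)\sin2m\alpha-2ka\cos2m\alpha\right].$$
Then
$$Q_n(\nu)=\frac6{(n+1)(n+2)}\,[q^n]\left(\frac q{z(q)}\right)^n.$$
For $\nu=0$ the same formula holds with $z(q)=-\frac12\sum_{N\ge1}N\big(3\sigma_3(N)-(4N-3)\sigma_1(N)\big)q^N$.
\end{theorem}

From this we obtain the asymptotics at every temperature.

\begin{theorem}\label{th:asymp}
Let $\nu_c\approx1.3554$ be the unique solution in $(1,\infty)$ of
$$\arctan\sqrt\nu=\frac{\pi(\nu-1)}{\sqrt{4+\nu-2\nu^2}}.$$
For every $\nu\ge0$ other than $\nu_c$ there are constants $c(\nu),z_c(\nu)>0$ such that
$$Q_n(\nu)\sim c(\nu)\,n^{-5/2}z_c(\nu)^{-n}.$$
At $\nu_c$, writing $\alpha_c=\arctan\sqrt{\nu_c}$, we have
$$Q_n(\nu_c)\sim\frac{24\pi(\pi-\alpha_c)}{n^2\log^2n}\left(\frac{48\,\nu_c^{5/2}\alpha_c^3}{\pi^2(\nu_c-1)^3}\right)^n.$$
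\end{theorem}

The case $\nu=0$ settles the question of \cite{NRR}.

\begin{theorem}\label{th:var}
Let $X_n$ be the number of perfect matchings of a uniformly random labelled bridgeless cubic planar graph with $2n$ vertices. Then
$$\Var(X_n)\sim\ex(X_n^2)\sim c\,\lambda^n,$$
where $c>0$ and $\lambda\approx1.710$ is an explicit constant. The same holds for a uniformly random rooted cubic planar map with $2n$ vertices, with $c\approx3.777$ and $\lambda\approx1.5008$.
\end{theorem}

As in \cite{NRR}, bridgeless graphs are connected. The mean of $X_n$ found there grows by a factor $1.14196$ per vertex, so $\ex(X_n)^2$ grows like $1.7006^n$. For maps it grows like $(4/3)^n$. In both cases the standard deviation is exponentially larger than the mean. The statement for graphs uses the numerical values of a few explicit series, which we list in Section \ref{sec:graphs}.

Several other models on planar maps have been solved with elliptic functions. They include the $O(n)$ model \cite{EK}, the two-matrix model with interaction $ABAB$ \cite{KZ}, the problem of three-edge-colourings \cite{K3} and the six-vertex model \cite{K6}. The last solution was made rigorous in \cite{EZ}. The factor $(n\log n)^{-2}$ is known for Eulerian orientations \cite{BE}. Three-edge-colourings, which go back to Tutte's work on four-colourings of triangulations \cite{Tutte}, are pairs of \emph{disjoint} matchings and appear below as a limiting case. We borrow from these papers the use of a function with a multiplier on a torus. We also use the master loop equation of the two-matrix model \cite{Eynard}, and a form of the string equation of Whitham hierarchies \cite{Krichever}. We prove both in the form we need. The observation that makes the model solvable is that, in a suitable basis, its spectral curve is invariant under two linear involutions.

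Section \ref{sec:prelim} introduces flows and theta functions. Section \ref{sec:curve} contains the exact solution and Section \ref{sec:sing} the analysis of its singularity. In Section \ref{sec:graphs} we pass to perfect matchings and to graphs, and in Section \ref{sec:proofs} we prove the three theorems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Flows.}
Let $\{0,1,2,3\}$ be the Klein group, with $1+2=3$. A \emph{flow} on a cubic map assigns group elements to the edges so that the three values at each vertex add up to $0$. A pair of colourings of the dual defines a flow: an edge has value $0$ if its dual is monochromatic in both colourings, $3$ if it is monochromatic in neither, and $1$ or $2$ in the two remaining cases. By planarity every flow comes from exactly four pairs.

Give weight $w_a$ to each edge of value $a$, with $w_1=w_2=1$. This is the isotropic Ashkin--Teller model. Let $R_n(w_0,w_3)$ be the total weight of rooted cubic maps with $2n$ vertices carrying a flow, and $R(t)=\sum_{n\ge1}R_nt^n$. Let $D_n(v)$ count the same maps with an ordered pair of perfect matchings, with weight $v$ per common edge. Counting powers of $\nu$ gives
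\begin{equation}\label{eq:special}
Q_n(\nu)=\nu^nR_n(\nu,1/\nu),\qquad D_n(v)=\lim_{\nu\to0}\nu^nR_n(v\nu,1/\nu).
\end{equation}
We assume $w_0,w_3>0$ and $(w_0-1)(w_3-1)<0$, and define $p,\rho,c_0,\mu$ and $\alpha\in(0,\pi/2)$ by
$$p=\frac{w_0^{-1}+w_3^{-1}}4,\quad\rho=\frac{w_3^{-1}-w_0^{-1}}4,\quad c_0=\frac18-\frac1{4w_0},\quad\cos2\alpha=\frac{1/2-p}\rho,\quad\mu=\rho\sin2\alpha.$$
For $(w_0,w_3)=(\nu,1/\nu)$ this gives
\begin{equation}\label{eq:ising}
\tan^2\alpha=\nu,\qquad\mu=\frac{\nu-1}{2\sqrt\nu},\qquad-\frac{c_0}{\mu^2}=\frac{2-\nu}{2(1-\nu)^2}.
\end{equation}

\paragraph{Theta functions.}
We refer to \cite{WW} for the standard facts in this paragraph. Let $\operatorname{Im}\tau>0$ and $q=e^{2\pi i\tau}$. Let $\theta_1,\dots,\theta_4$ and $\wp$ be the Jacobi and Weierstrass functions of the lattice $\pi\mathbb Z+\pi\tau\mathbb Z$. A meromorphic function $f$ has \emph{type $\alpha$} if $f(u+\pi)=f(u)$ and $f(u+\pi\tau)=e^{-2i\alpha}f(u)$. An entire function of type $\alpha$ is zero. A non-zero function of type $\alpha$ has as many zeros as poles, and the sum of its zeros minus the sum of its poles is $-\alpha$ modulo the lattice. The basic example is
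\begin{equation}\label{eq:F}
F(u)=\frac{\theta_1'(0)\theta_1(u+\alpha)}{\theta_1(u)\theta_1(\alpha)}=\cot u+\cot\alpha+4\sum_{m,k\ge1}q^{mk}\sin(2m\alpha+2ku).
\end{equation}
For $0<\operatorname{Im}u<\pi\operatorname{Im}\tau$ it equals $-2i\sum_{k\in\mathbb Z}e^{2iku}/(1-e^{2i\alpha}q^k)$. Put
$$\zeta=\frac{\theta_1'(\alpha)}{\theta_1(\alpha)},\qquad\delta_j=-\frac{\theta_j'(\alpha)}{\theta_j(\alpha)}\quad(j=2,3,4),\qquad P=\wp(\alpha),\qquad P'=\wp'(\alpha).$$
Then $F=u^{-1}+F_0+F_1u+F_2u^2+\cdots$ with
\begin{equation}\label{eq:Fj}
F_0=\zeta,\qquad F_1=(\zeta^2-P)/2,\qquad F_2=(\zeta^3-3\zeta P-P')/6.
\end{equation}
Comparing poles gives Lam\'e's equation
\begin{equation}\label{eq:lame}
F''=2\zeta F'+GF,\qquad G(u)=2\wp(u)+P-\zeta^2.
\end{equation}
At the half-periods $\omega_2=\pi/2$, $\omega_3=(\pi+\pi\tau)/2$ and $\omega_4=\pi\tau/2$ we have $F\ne0$ and $F'/F=-\delta_j$. The addition formula reads
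\begin{equation}\label{eq:add}
\zeta+\delta_j=\frac{-P'}{2(P-\wp(\omega_j))},\qquad\text{whence}\quad(\zeta+\delta_k)(\zeta+\delta_l)=P-\wp(\omega_j)
\end{equation}
for $\{j,k,l\}=\{2,3,4\}$. In particular the $\delta_j$ are distinct. The product formulas give
\begin{equation}\label{eq:d34}
\delta_3+\delta_4=-8\sin4\alpha\sum_{n\ge1\text{ odd}}\frac{q^n}{1-2q^n\cos4\alpha+q^{2n}}.
\end{equation}

\paragraph{Coefficients.}
We use Pringsheim's theorem and the transfer theorems of \cite[Chapter VI]{FS}. Suppose that $f$ has radius of convergence $t_c$, has no other singularity of that modulus, and extends analytically to a neighbourhood of $t_c$ slit along $[t_c,\infty)$. If $f$ is equivalent there to $(1-t/t_c)^{-1/2}$, to a quadratic-free expansion $a_0+a_1(1-t/t_c)+(1-t/t_c)^{3/2}(1+o(1))$, or to $(1-t/t_c)^{-1}\log^{-2}\frac1{1-t/t_c}$, then $t_c^n[t^n]f$ is asymptotic to $(\pi n)^{-1/2}$, $\frac3{4\sqrt\pi}n^{-5/2}$, or $\log^{-2}n$, respectively.

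\section{Two Ising models and a curve of genus one}\label{sec:curve}

\subsection{Tutte equations}

Write $t=g^2$. For a word $w$ in non-commuting letters $E_0,\dots,E_3$, consider planar maps with a distinguished vertex whose half-edges carry, in order, the values listed by $w$. All other vertices are cubic, satisfy the flow condition, and have weight $g$. Let $\av w$ be the total weight of these maps, with $\av1=1$, and extend by linearity.

This functional is invariant under cyclic shifts, and it vanishes unless the values in $w$ add up to $0$. For small $g$ we have $|\av w|\le K^{|w|}$ for a constant $K$, since the number of rooted planar maps grows exponentially. For a letter $L$ write $\av{\partial_Lw}=\sum_{w=w'Lw''}\av{w'}\av{w''}$. Contracting the first edge gives
$$\frac{\av{E_aw}}{w_a}=g\sum_{b+c=a}\av{E_bE_cw}+\av{\partial_{E_a}w}.$$

Now change letters to $B=E_0+E_3$, $\bar B=E_0-E_3$, $A=E_1+E_2$ and $\bar A=E_1-E_2$. The functional is invariant under exchanging barred and unbarred letters. Adding the equations for $a=0,3$, and those for $a=1,2$, we get
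\begin{align}
\av{(pB-\rho\bar B-\tfrac g2(B^2+A^2))w}&=\av{\partial_Bw},\label{eq:T1}\\
\av{(A-g(BA+AB))w}&=2\av{\partial_Aw}.\label{eq:T2}
\end{align}
Put $X=\frac12-gB$ and $Y=\frac12-g\bar B$. Any function analytic near $\frac12$ can be evaluated at $X$ or $Y$ when $g$ is small. Define $m_j=\av{X^j}$, $W(x)=\av{(x-X)^{-1}}$, and
$$\Phi(x)=\frac{x^2}2+\Big(p-\frac12\Big)x+c_0-tW(-x),\qquad y(x)=\frac{\Phi(x)-tW(x)}\rho.$$
The function $y(x)$ is meromorphic on the sphere minus two discs of radius $K|g|$ about $\pm\frac12$. The function
\begin{equation}\label{eq:eta}
\eta=\rho y(x)-\Big(p-\frac12\Big)x=\frac{x^2}2+c_0-2t\sum_{j\text{ odd}}m_jx^{-j-1}
\end{equation}
is even in $x$. This is the first of our two symmetries. The second comes from the next lemma.

\begin{lemma}\label{le:loop}
There is a function $\kappa(x,y)$, symmetric in $x,y$ and analytic in $(x,y,t)$ near $(\frac12,\frac12,0)$, where it equals $(p^2-\rho^2)/\rho\ne0$, with the following property. For $x$ in a fixed small ring about $\frac12$ and $t$ small, $y=y(x)$ satisfies
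\begin{equation}\label{eq:curve}
(\Phi(x)-\rho y)(\Phi(y)-\rho x)=t\,\kappa(x,y).
\end{equation}
Moreover $m_3/6-c_0m_1=\mathrm{const}-t(3+R(t))/6$.
\end{lemma}

\begin{proof}
We first eliminate $A$. Let $w$ be a word in $X,Y$. Equation \eqref{eq:T2} applied to $X^iAwX^j$ reads
$$\av{(X^{j+1}AX^i+X^jAX^{i+1})Aw}=2\av{X^i}\av{X^jw}.$$
By linearity we may replace the monomial $x_1^jx_2^i$ by $1/(x_1+x_2)$. This gives $\av{A^2w}=-2\av{W(-X)w}$. Then \eqref{eq:T1} becomes
\begin{equation}\label{eq:T3}
\av{(\Phi(X)-\rho Y)w}=t\av{\partial_Xw},
\end{equation}
and the same holds with $X$ and $Y$ exchanged.

Let $H(y,Y)=(\Phi(y)-\Phi(Y))/(y-Y)$, $U=\av{(x-X)^{-1}H(y,Y)}$ and $N=\av{H(x,X)H(y,Y)}$. The exchanged equation gives $\av{\Phi(Y)(x-X)^{-1}}=\rho(xW(x)-1)$. Using this, \eqref{eq:T3} with $w=(x-X)^{-1}H(y,Y)$ becomes
$$\rho\,(y(x)-y)\,U=N-\rho(\Phi(y)-\rho x)W(x)-\rho^2.$$
Set $y=y(x)$, so that $tW(x)=\Phi(x)-\rho y$. We obtain \eqref{eq:curve} with $\kappa=N/\rho-\rho$. The function $N$ is symmetric, and $N=p^2$ at $(\frac12,\frac12,0)$.

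For the last claim, note that $R=g\av{B^3+3BA^2}$. Equation \eqref{eq:T1} with $w=1$ gives $\av B=gw_0\av{B^2+A^2}$, and \eqref{eq:T2} with $w=A$ gives $\av{A^2}=2+2g\av{BA^2}$. Hence, up to a constant,
$$\av{X^3/6-c_0X}=-\frac{g\av B}{4w_0}+\frac{t\av{B^2}}4-\frac{g^3\av{B^3}}6=-\frac t4\av{A^2}-\frac{g^3\av{B^3}}6=-\fr t6(3+R).\qedhere$$
\end{proof}

\subsection{Uniformization}

For $\beta\ne0$ let
$$\varphi(u)=\beta^{-2}\big(F'(u)+\beta F(u)\big),$$
and let $e$ and $o$ be its even and odd parts. The Laurent expansion at $0$ shows that
\begin{equation}\label{eq:C}
e+o^2=-\tfrac12C+O(u^2),\qquad\text{where}\quad C(\beta,q)=-\frac{2F_0}\beta-\frac{6F_1}{\beta^2}-\frac{8F_2}{\beta^3}.
\end{equation}
Let $\Pi(\beta,q)$ be the mean of the elliptic function $\varphi(-u)\varphi'(u)$ over a horizontal period. By the Fourier expansion of $F$,
\begin{equation}\label{eq:Pi}
\beta^4\Pi=\sum_{k\in\mathbb Z}\frac{2ik(\beta+2ik)^2}{\sin^2(\alpha+k\pi\tau)}=16\sum_{m,k\ge1}mk\,q^{mk}\left[(\beta^2-4k^2)\sin2m\alpha+4k\beta\cos2m\alpha\right].
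\end{equation}

\begin{lemma}\label{le:unif}
The system
\begin{equation}\label{eq:system}
C(\beta,q)=-c_0/\mu^2,\qquad t=-\mu^3\,\Pi(\beta,q)
\end{equation}
has a unique analytic solution with $\beta=4\mu$ and $q=0$ at $t=0$, and $q=(w_0-w_3)t+O(t^2)$. For small $t>0$, the functions $x=2i\mu\,o(u)$ and $\eta=2\mu^2e(u)$ satisfy \eqref{eq:eta} near $u=0$.
\end{lemma}

\begin{proof}
At $q=0$ we have $C=2\beta^{-2}-2\beta^{-1}\cot\alpha$. For $\beta=4\mu$ this equals $-c_0/\mu^2$, and $\beta^3\partial_\beta C=-4/w_0\ne0$. At the same point \eqref{eq:Pi} gives $-\mu^3\partial_q\Pi=1/(w_0-w_3)$. The first claim follows from the implicit function theorem.

By Lemma \ref{le:loop}, $\xi_1=(\Phi(x)-\rho y)/\sqrt\kappa$ and $\xi_2=(\Phi(y)-\rho x)/\sqrt\kappa$ are local coordinates near $(\frac12,\frac12)$. Fix a small $\epsilon$ and let $t>0$ be much smaller. Then
$$\mathcal A=\{\xi_1\xi_2=t,\ |\xi_1|<\epsilon,\ |\xi_2|<\epsilon\}$$
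is an annulus whose modulus tends to infinity as $t\to0$. One end of $\mathcal A$ is the graph of $y(x)$ over a ring about $\frac12$. The involution $(x,y)\mapsto(y,x)$ exchanges the two ends.

Let $\mathcal D$ be the $x$-sphere minus the disc enclosed by this ring and minus the opposite disc. Glue $\mathcal D$ to $\mathcal A$ by $x\mapsto(x,y(x))$ on the ring about $\frac12$, and by $x\mapsto(y(-x),-x)$ on the ring about $-\frac12$. The result is a torus. It has an involution, equal to $x\mapsto-x$ on $\mathcal D$ and to the exchange on $\mathcal A$.

Uniformize the torus by $u\in\mathbb C/(\pi\mathbb Z+\pi\tau\mathbb Z)$. We place $x=\infty$ at $u=0$, let $\pi$ be the period around $\mathcal A$, and let the ring about $\frac12$ be the upper side of the lift of $\mathcal D$ containing $0$. The involution fixes $0$, so it is $u\mapsto-u$.

Continue the pair $(x,y)$ upwards from $\mathcal D$ through $\mathcal A$. By the gluing rule and the evenness of $\eta$,
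$$(x,y)(u+\pi\tau)=(y(-x),-x)(u)=(y+2x\cos2\alpha,\,-x)(u).$$
So $x$ and $y$ extend meromorphically to $\mathbb C$, and $f=x+i\eta/\mu$ has type $\alpha$. The odd part of $f$ is $x$, and its only poles are double poles at the lattice points. Therefore $f$ is a linear combination of $F$ and $F'$. The relation $\eta\sim x^2/2$ at $u=0$ forces $f=2i\mu\varphi$ for some $\beta\ne0$. This is the claimed parametrization.

Comparing \eqref{eq:eta} with \eqref{eq:C} gives $C=-c_0/\mu^2$. Integrating around $\frac12$ gives
$$-2\pi it=\oint\eta\,dx=4i\mu^3\oint e\,do=2\pi i\mu^3\Pi.$$
So \eqref{eq:system} holds.

It remains to identify the solution. As $t\to0$ the modulus of $\mathcal A$ diverges. Hence $q\to0$, and $\mathcal A$ contains a horizontal circle. The mean of $x$ on this circle is $2\mu/\beta$, and it is within $O(\epsilon)$ of $\frac12$. Since $\epsilon$ is arbitrary, $\beta\to4\mu$.
\end{proof}

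\subsection{The generating function}

A dot denotes the derivative, at fixed $u$, along a tangent vector to the $(\beta,\tau)$-plane. Note that
\begin{equation}\label{eq:dot}
\dot\varphi(u+\pi\tau)=e^{-2i\alpha}\big(\dot\varphi(u)-\pi\dot\tau\varphi'(u)\big).
\end{equation}

\begin{lemma}\label{le:wr}
If $\dot C=0$, then $\dot\varphi(u)\varphi'(-u)+\dot\varphi(-u)\varphi'(u)=\dot\Pi$ for all $u$.
\end{lemma}

\begin{proof}
The left side is elliptic by \eqref{eq:dot}. With $r=e+o^2+C/2=O(u^2)$, it equals $2(\dot eo'-\dot oe')=2(\dot ro'-\dot or')$, which is bounded at $0$. So it is constant. Integration by parts shows that its mean is $\dot\Pi$.
\end{proof}

\begin{lemma}\label{le:gf}
The solution of \eqref{eq:system} satisfies
\begin{align}
\log\frac q{(w_0-w_3)t}&=\sum_{n\ge1}\frac{(n+1)(n+2)}{6n}R_nt^n,\label{eq:logq}\\
\frac{4\mu}\beta&=1-2w_0\frac d{dt}\Big(t^2\sum_a\av{E_a^2}\Big).\label{eq:beta}
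\end{align}
\end{lemma}

\begin{proof}
Here dots are derivatives in $t$. Lemma \ref{le:wr} gives $\dot\eta x'-\dot x\eta'=2i\mu^3\dot\Pi=-2i$. By \eqref{eq:eta}, this says that $\sum_{j\text{ odd}}\frac d{dt}(tm_j)\,x^{-j-1}dx=i\,du$. Taking residues at $u=0$,
\begin{equation}\label{eq:res}
\Res x^j\,du=i\,\tfrac d{dt}(tm_j)\qquad(j\text{ odd}).
\end{equation}
The case $j=1$ is \eqref{eq:beta}, because $m_1=\frac12-g\av{E_0}=\frac12-tw_0\sum_a\av{E_a^2}$.

The function $\Omega(u)=\varphi(-u)\varphi'(u)+\varphi(u)\varphi'(-u)$ is even and elliptic, and $\eta\,dx-x\,d\eta=2i\mu^3\Omega\,du$. Its integral over the period $\pi$ is $2\pi\Pi$. Let $J$ be its integral over the period $\pi\tau$. Integrating $u\Omega$ around a period parallelogram gives
$$J-2\pi\tau\Pi=2i\Res u\Omega\,du.$$
By Lemma \ref{le:wr}, $\dot\Omega=2\dot\Pi+\big(\varphi(-u)\dot\varphi(u)-\varphi(u)\dot\varphi(-u)\big)'$. By \eqref{eq:dot}, the expression in brackets changes by $-\pi\dot\tau\Omega$ over the period $\pi\tau$, which cancels the contribution of the moving endpoint in $J$. Thus $\dot J=2\pi\tau\dot\Pi$. Differentiating the last display, we get
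$$t\,\frac{\dot q}q=i\,\frac d{dt}\Res u\,(\eta\,dx-x\,d\eta).$$
Now $\eta\,dx-x\,d\eta$ differs from $d(c_0x-x^3/6)$ by a form that is holomorphic at $0$. So the residue equals $\Res(x^3/6-c_0x)\,du$. By \eqref{eq:res} and Lemma \ref{le:loop},
\begin{equation}\label{eq:tq}
t\,\frac{\dot q}q=\frac16\,\frac{d^2}{dt^2}\big(t^2(3+R)\big)=1+\sum_{n\ge1}\frac{(n+1)(n+2)}6R_nt^n.
\end{equation}
This integrates to \eqref{eq:logq}.
\end{proof}

\section{The dominant singularity}\label{sec:sing}

\subsection{Cusps}

A \emph{cusp} is a point $u$ with $\varphi'(u)=\varphi'(-u)=0$. The function $\varphi'$ has three zeros, with sum $-\alpha$. So a cusp is a half-period unless $\varphi'(-\alpha)=0$. By \eqref{eq:lame}, the latter means $\beta=-2\zeta$.

Let $\{j,k,l\}=\{2,3,4\}$. From \eqref{eq:add} and $\sum\wp(\omega_j)=0$ we get $G(\omega_j)=\delta_j(\delta_k+\delta_l+2\zeta)-\delta_k\delta_l$. Hence
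\begin{equation}\label{eq:Psi}
\Psi_j:=\frac{\beta^2\varphi'(\omega_j)}{F(\omega_j)}=G(\omega_j)-\delta_j(\beta+2\zeta)=\delta_j(\delta_k+\delta_l-\beta)-\delta_k\delta_l.
\end{equation}
Suppose that $\Psi_j=0$ and that the $\delta$'s are non-zero. Differentiate \eqref{eq:lame} twice, using $G'(\omega_j)=0$ and $\wp''(\omega_j)=2(\zeta+\delta_k)(\zeta+\delta_l)(\delta_j-\delta_k)(\delta_j-\delta_l)$. At $\omega_j$ this gives
\begin{equation}\label{eq:higher}
\frac{\beta^2\varphi''}F=-(\delta_j-\delta_k)(\delta_j-\delta_l)(\beta+2\zeta),\qquad\frac{\beta^2\varphi'''}F=2(\delta_j-\delta_k)(\delta_j-\delta_l)\,\delta_k\delta_l\,\mathcal N,
\end{equation}
where $\mathcal N=2+\zeta(\delta_2^{-1}+\delta_3^{-1}+\delta_4^{-1})$.

\begin{lemma}\label{le:cusp}
Let $\beta\ne0$ and $0<|q|<1$.
\begin{enumerate}
\item[(a)] If there is no cusp, then $(\beta,q)\mapsto(C,\Pi)$ is locally invertible.
\item[(b)] Suppose that the only cusp is a half-period $\omega$ and that $\varphi''(\omega)\varphi'''(\omega)\ne0$. Then $q$ is a local coordinate on the level curve of $C$. Along this curve $\varphi'(\omega)$ has a simple zero and $\Pi$ has a non-degenerate critical point.
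\end{enumerate}
\end{lemma}

\begin{proof}
Take a tangent vector with $\dot C=\dot\Pi=0$, and put $\ell=\dot\varphi/\varphi'$. By Lemma \ref{le:wr}, $\ell$ is odd, so its poles are cusps. It is $\pi$-periodic, and $\ell(u+\pi\tau)=\ell(u)-\pi\dot\tau$. If $\ell$ has no pole, it is therefore zero, and then $\dot\tau=\dot\beta=0$. This proves (a).

In case (b), Lemma \ref{le:wr} at $u=\omega$ shows that $\dot C=0$ implies $\dot\Pi=0$. For a non-zero vector with $\dot C=0$, the function $\ell$ thus has exactly one pole modulo the lattice, a simple one, with residue $b\ne0$. It cannot be elliptic, so $\dot\tau\ne0$. This shows that $\partial_\beta C\ne0$.

Move along the level curve with a parameter $s$, letting $\omega$ move with the lattice. By oddness, $\ell(\omega+\epsilon)+\dot\omega=b/\epsilon+O(\epsilon)$. Therefore
$$\frac d{ds}\varphi(\omega+\epsilon)=(\ell+\dot\omega)\,\varphi'(\omega+\epsilon)=b\varphi''(\omega)+\frac b2\varphi'''(\omega)\epsilon+O(\epsilon^2).$$
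So $\varphi(\omega)$ and $\varphi'(\omega)$ both have non-zero derivative. Finally, at every point of the level curve, Lemma \ref{le:wr} at $u=\omega$ shows that $\dot\Pi$ is a non-zero constant times $\varphi'(\omega)\frac d{ds}\varphi(\omega)$.
\end{proof}

From now on in this section $(w_0,w_3)=(\nu,1/\nu)$, with $\nu>0$ and $\nu\ne1$. We follow the real solution of \eqref{eq:system} as $t$ increases from $0$. As long as it stays analytic, the series in Lemma \ref{le:gf} converge, by Pringsheim's theorem. Hence $|q|$ and $|\beta|$ are increasing, and $|q|\ge|w_0-w_3|t$.

Suppose that the solution first meets a cusp at $t=t_c$, and that Lemma \ref{le:cusp}(b) applies there. Then $q$ is an analytic function of $\sqrt{t_c-t}$ with a non-zero linear term. So $t_c$ is the radius of convergence of $R$, and for some $b>0$
\begin{equation}\label{eq:generic}
t\dot q/q\sim b\,(1-t/t_c)^{-1/2}
\end{equation}
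in a slit neighbourhood of $t_c$. We show that this is what happens for every $\nu\ne\nu_c$.

\subsection{The ferromagnetic case}

Let $\nu>1$. Then $\pi/4<\alpha<\pi/2$, $\mu>0$ and $0<q<1$. Write $\tau=i/L$, $c=-\cos2\alpha\in(0,1)$ and $k_n=\cosh(n\pi/L)$. With sums over $n\in\mathbb Z$, put
$$E=\sum_{n\text{ even}}\frac1{k_n+c},\qquad O_\pm=\sum_{n\text{ odd}}\frac1{k_n\pm c}.$$
The product formulas give $\zeta=E\sin2\alpha$, $\delta_3=O_-\sin2\alpha$ and $\delta_4=-O_+\sin2\alpha$. Together with \eqref{eq:add}, this shows that $\zeta>0$, $\delta_2>\delta_3>0>\delta_4$ and $\delta_3+\delta_4>0$.

We also have $\mathcal N>0$. Indeed, $O_--O_+\le2cO_-/(k_1+c)$. Comparing terms gives $E\le(1+c)^{-1}+O_+$, so $cE<1+cO_+\le(k_1+c)O_+$. Hence $E(O_+^{-1}-O_-^{-1})<2$, which means $\mathcal N>\zeta/\delta_2$.

By \eqref{eq:Psi}, $\omega_j$ is a cusp exactly when $\beta=\beta_j(q):=\delta_k+\delta_l-\delta_k\delta_l/\delta_j$. Since
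$$\beta_j-\beta_k=(\delta_k-\delta_j)\Big(1-\frac{\delta_l(\delta_j+\delta_k)}{\delta_j\delta_k}\Big),$$
the signs above give $0<\beta_2<\beta_3<\beta_4$. Consider the region
$$\mathcal R=\{(\beta,q):0<q<1,\ \beta_2(q)<\beta<\beta_3(q)\}.$$
There is no cusp in $\mathcal R$. By \eqref{eq:higher}, Lemma \ref{le:cusp}(b) applies at every point of its two boundary curves. As $q\to0$ we have $\beta_2\to0$ and $\beta_3\to2\tan\alpha$, while $4\mu=2\tan\alpha-2\cot\alpha$. So our solution starts in $\mathcal R$. Either it reaches a boundary curve, and then \eqref{eq:generic} holds, or $q\to1$.

To decide between the two, let $L\to\infty$ and put $\gamma=2\alpha/\pi$. Jacobi's imaginary transformation gives $\delta_2/L\to\gamma$, $\delta_3/L\to\gamma$, $\delta_4/L\to\gamma-1$, and
\begin{equation}\label{eq:dual}
F(u)=Le^{-\gamma Lu}\Big(\coth Lu+\coth L\alpha-4\sum_{m,k\ge1}e^{-2\pi Lmk}\sinh(2mL\alpha+2kLu)\Big).
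\end{equation}
Hence $\beta/L\to\gamma$ uniformly in the closure of $\mathcal R$. Also, up to errors $O(e^{-2\alpha L})$,
$$F_0/L=1-\gamma,\qquad F_1/L^2=\tfrac13-\gamma+\tfrac12\gamma^2,\qquad F_2/L^3=-\tfrac13\gamma+\tfrac12\gamma^2-\tfrac16\gamma^3.$$
Substituting in \eqref{eq:C}, we find that, uniformly in the closure of $\mathcal R$,
$$C\to C_*=\frac13+\frac{\pi^2}{6\alpha^2}\qquad\text{as }q\to1.$$

By Lemma \ref{le:cusp}(b), the level curves of $C$ are transversal to the boundary curves. So $C$ is strictly monotone along each boundary curve, and it never takes the limit value $C_*$ there. Consequently $q\to1$ along our solution if and only if $-c_0/\mu^2=C_*$. By \eqref{eq:ising}, this condition is
$$\frac\alpha\pi=\frac{\nu-1}{\sqrt{4+\nu-2\nu^2}}.$$
Where it is defined, the right side increases from $0$ to $\infty$ with slope at least $1/\sqrt3$. The left side starts at $1/4$ and has slope at most $1/(4\pi)$. So there is exactly one solution $\nu_c$, and \eqref{eq:generic} holds for all other $\nu>1$.

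\subsection{The critical point}

Let $\nu=\nu_c$. We let $L$ be complex, with $\operatorname{Re}L\to\infty$ and $\operatorname{Im}L$ bounded. The limit of $L\,\partial_\beta C$ at $\beta=\gamma L$ is $2(\gamma-2)/\gamma^3\ne0$. So the solution $\beta$ of $C=C_*$ is holomorphic in $L$, and $\beta=\gamma L(1+O(e^{-2\alpha L}))$.

For real $L$, the first sum in \eqref{eq:Pi} is a Riemann sum. Putting $\xi=\alpha+i\pi k/L$ and moving the contour to the imaginary axis, we get
$$\Pi\to\frac8{\pi^3\gamma^4}\int_{\alpha-i\infty}^{\alpha+i\infty}\frac{(\xi-\alpha)\xi^2}{\sin^2\xi}\,\frac{d\xi}{i\pi}=-\frac{8\alpha}{\pi^4\gamma^4}\int_{-\infty}^\infty\frac{s^2\,ds}{\sinh^2s}=-\frac{\pi^2}{6\alpha^3}.$$
Therefore $t$ increases to
\begin{equation}\label{eq:tc}
t_c=\frac{\pi^2\mu^3}{6\alpha^3}=\frac{\pi^2(\nu-1)^3}{48\,\nu^{3/2}\alpha^3}.
\end{equation}

To find the rate, take $u=\pi/2+\epsilon$ with $|\epsilon|\le1/|L|$, and put $\chi=e^{-(\pi-2\alpha)L}$. Since $\alpha>\pi/4$, we have $e^{-2\alpha L}=o(\chi)$. So \eqref{eq:dual} reads
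$$F(u)=2Le^{-\gamma Lu}\big(1-\chi e^{2L\epsilon}+o(\chi)\big).$$
It follows that
$$\varphi(\pi/2)\sim-4\gamma^{-2}e^{-(\pi-\alpha)L},\qquad\varphi'(\pi/2)\sim(2-\gamma)L\,\varphi(\pi/2).$$
These estimates can be differentiated in $L$, by Cauchy's formula. Lemma \ref{le:wr} at $u=\pi/2$ now gives, for some $b>0$,
$$\frac{dt}{dL}=-2\mu^3\varphi'(\pi/2)\frac{d\varphi(\pi/2)}{dL}\sim b\,Le^{-2(\pi-\alpha)L}\sim2(\pi-\alpha)(t_c-t).$$

Thus the derivative of $\log(t_c-t)$ with respect to $L$ tends to $-2(\pi-\alpha)$. This function is therefore univalent on a half-strip, and $L$ is an analytic function of $t$ in a slit neighbourhood of $t_c$. There $2(\pi-\alpha)L\sim-\log(1-t/t_c)$. As $\log q=-2\pi/L$, we conclude that
\begin{equation}\label{eq:critical}
t\,\frac{\dot q}q\sim\frac{4\pi(\pi-\alpha)}{(1-t/t_c)\log^2(1-t/t_c)}.
\end{equation}

\subsection{The antiferromagnetic case}

Let $0<\nu<1$. Then $\alpha<\pi/4$, $q<0$ and $\beta\le4\mu<0$. The numbers $\zeta$ and $\delta_2$ are real. The numbers $\delta_3$ and $\delta_4$ are distinct and conjugate, and $\delta_3+\delta_4>0$ by \eqref{eq:d34}.

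Put $s=\sin^2\alpha=\nu/(1+\nu)<\frac12$ and $s_n=-(1-q^n)^2/(4q^n)$ for $n\ge1$. The product formula for $\theta_1$ gives
$$\zeta=(1-sK(s))\cot\alpha,\qquad P=s^{-1}-\tfrac13-sK_1,\qquad-P'=(s^{-2}+K_2)\sin2\alpha,$$
where
$$K(s)=\sum_n\frac2{s_n-s},\qquad K_1=\sum_n\frac{4s_n^2-6s_n+2s}{s_n(s_n-s)^2},\qquad K_2=\sum_n\frac{4s_n^2-6s_n+s(4s_n-2)}{(s_n-s)^3}.$$

\begin{lemma}\label{le:anti}
If $s_1\ge2.8$, then $\zeta>0$ and $C(-2\zeta,q)<(2-\nu)/(2(1-\nu)^2)$. If $s_1=2.8$, then $G(\pi/2)<0$.
\end{lemma}

\begin{proof}
The $s_n$ alternate in sign, and $|s_{n+1}|>7|s_n|$. Also $s_2=4s_1(1-s_1)$ and $s_3=s_1(4s_1-3)^2$. Consider the three series above, the series $K(1)$, and
$$K_3=\sum_n\frac{s_n-1}{s_n(s_n-s)}.$$
In each of them, the product of $s_n$ and the $n$-th term is positive and varies with $n$ by a factor less than $3$. So the terms alternate in sign and decrease in modulus.

It follows that $K_1>0$ and $K_3>0$. With $d=s_1-\frac12\ge2.3$, it also follows that $K_2<(4d^2-2)/d^3<5/3$. Next, $K(s)<2/(3-s)$. This is clear if $s_1\ge3$, and otherwise
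$$K(s)<\frac2{2.8-s}-\frac2{24.5}+\frac2{187}<\frac2{2.8-s}-0.07<\frac2{3-s}.$$
Hence $h=1-sK(s)$ is positive and $1/h<1+2\nu/3$. By \eqref{eq:Fj} and \eqref{eq:C},
\begin{align*}
C(-2\zeta,q)&=\frac5{12}+\frac P{4\zeta^2}-\frac{P'}{6\zeta^3}=\frac5{12}+\frac{1+2\nu/3-\nu sK_1}{4h^2}+\frac{1+\nu+\nu sK_2}{3h^3}\\
&<\frac5{12}+\Big(1+\frac{2\nu}3\Big)^3\Big(\frac7{12}+\frac\nu3+\frac{5\nu^2}9\Big)=1+\frac32\nu+2\nu^2+\frac{140}{81}\nu^3+\frac{68}{81}\nu^4+\frac{40}{243}\nu^5.
\end{align*}
This is less than $\sum_{j\ge0}(1+j/2)\nu^j=(2-\nu)/(2(1-\nu)^2)$.

Finally, $\wp(\pi/2)=\frac23-K(0)-K(1)$ and $(1-s)K(s)-K(0)=-2sK_3$. Therefore
$$G(\pi/2)=2(1-K(1))-4sK_3-sK_1-s(1-s)K(s)^2.$$
When $s_1=2.8$ we have $K(1)>2/1.8-2/21.16>1$, so $G(\pi/2)<0$.
\end{proof}

For small $t$ our solution satisfies
$$s_1>2.8,\qquad\beta+2\zeta>0,\qquad\delta_2>0,\qquad\Psi_2>0,$$
since the last three quantities tend to $2\tan\alpha$, $\tan\alpha$ and $2(1-\nu)$. By \eqref{eq:Psi}, $\Psi_3-\Psi_4=(\delta_3-\delta_4)(2\delta_2-\beta)$. This is non-zero when $\delta_2\ge0$, and then the conjugate numbers $\Psi_3$ and $\Psi_4$ are non-zero. So there is no cusp while the four inequalities hold, and the solution continues analytically up to a first point where one of them becomes an equality.

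At that point $\beta+2\zeta>0$, by Lemma \ref{le:anti}. Also $\delta_2>0$, since otherwise $\Psi_2=-|\delta_3|^2<0$. And $s_1>2.8$, since otherwise $\Psi_2=G(\pi/2)-\delta_2(\beta+2\zeta)<0$. Hence $\Psi_2=0$, and $\pi/2$ is the only cusp. All terms of $\mathcal N=2+\zeta/\delta_2+\zeta(\delta_3+\delta_4)/|\delta_3|^2$ are positive. So Lemma \ref{le:cusp}(b) applies, and \eqref{eq:generic} holds for every $\nu\in(0,1)$.

\subsection{Uniqueness of the dominant singularity}

\begin{lemma}\label{le:aper}
Suppose that $\sum R_nt^n/n$ converges at its radius of convergence $t_c$. Then it is analytic at every other point of the circle $|t|=t_c$. The same holds for $\sum D_n(v)t^n/n$ when $v>0$.
\end{lemma}

\begin{proof}
The series $\sum R_nt^n/(6n)$ counts unrooted maps with weight $1/|\mathrm{Aut}|$. A \emph{digon} is a face bounded by two parallel edges. For $n\ge2$ distinct digons are vertex-disjoint. Suppressing all of them at once leaves either a circle or a cubic map $M'$ with a flow.

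Conversely, we insert a sequence of digons in each edge of $M'$, in such a way that every digon of $M'$ receives at least one. An insertion in an edge of value $a$ has weight $\kappa_at$ for some $\kappa_a>0$. Circles contribute multiples of $\log(1-\kappa_at)$, so $\kappa_at_c<1$.

Put $h_a=1/(1-\kappa_at)$. A digon of $M'$ contributes a factor $h_bh_c-1$, and every other edge a factor $h_a$. If $M'$ has $2k\ge4$ vertices, at least $k$ of its edges are in no digon. If $|t_0|=t_c$ and $t_0\ne t_c$, then $|h_a(t_0)|<h_a(t_c)$ for all $a$. So for $t$ near $t_0$, the term of $M'$ is at most its value at $t_c$ in modulus, and the sum converges uniformly.
\end{proof}

\section{From cubic maps to cubic planar graphs}\label{sec:graphs}

\subsection{Pairs of perfect matchings}

Let $\Dq=q\,d/dq$, $S=\sum_N\sigma_1(N)q^N$ and $S_3=\sum_N\sigma_3(N)q^N$. Ramanujan's differential equations \cite{Ram} give the convolution identities
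\begin{equation}\label{eq:ram}
12S^2=5S_3+S-6\,\Dq S,\qquad24S\,\Dq^2S=3\,\Dq^2S_3+\Dq^2S-4\,\Dq^3S.
\end{equation}
In a map with two matchings, an edge has value $0$ if it is in both, $3$ if it is in neither, and $1$ or $2$ otherwise. Let $D(z)=\sum D_n(v)z^n$, and let $D^{(a)}$ be the part of $D$ in which the root edge has value $a$. If there are $k$ common edges, the four values occur $k$, $n-k$, $n-k$ and $n+k$ times. So
\begin{equation}\label{eq:reroot}
D^{(1)}=D^{(2)}=D/3-D^{(0)},\qquad D^{(3)}=D/3+D^{(0)}.
\end{equation}

\begin{lemma}\label{le:pairs}
Define $q=q(z)$ by $z=-\Dq S-\frac v2\big(3\,\Dq S_3+\Dq S-4\,\Dq^2S\big)$. Then
\begin{equation}\label{eq:pairs}
\log\frac{-q}z=\sum_{n\ge1}\frac{(n+1)(n+2)}{6n}D_n(v)z^n,\qquad\frac d{dz}\big(z^2(1+D^{(3)})\big)=-2S.
\end{equation}
Moreover $\Dq z=-(1+12vS)\,\Dq^2S$.
\end{lemma}

\begin{proof}
Take $(w_0,w_3)=(v\nu,1/\nu)$ and $t=\nu z$, and let $\nu\to0$. Up to factors $1+O(\nu)$ we have $\alpha^2=v\nu$ and $\mu=-1/(2\alpha)$. Also $-c_0/\mu^2=1+(\frac12+\frac1v)\alpha^2+O(\alpha^4)$.

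Write $-2/\beta=\alpha+b\alpha^3$. By \eqref{eq:F} and \eqref{eq:C}, $C=1+(b+\frac16-4S)\alpha^2+O(\alpha^4)$. So $b\to\frac13+\frac1v+4S$, coefficientwise in $q$. In \eqref{eq:Pi} the leading terms cancel by the symmetry between $m$ and $k$, and the next ones give
$$z\to\frac v2\sum_{m,k\ge1}mk\,q^{mk}\Big(2m^2k-\frac43m^3-2bm\Big)=v\Big(\Dq^2S-\frac23\Dq S_3-b\,\Dq S\Big).$$
The first identity in \eqref{eq:ram} turns this into the stated expression for $z$. The second gives the formula for $\Dq z$.

The first equation in \eqref{eq:pairs} is the limit of \eqref{eq:logq}, by \eqref{eq:special}. For the second, use \eqref{eq:beta}. We have $1-4\mu/\beta\sim-4v\nu S$ and $\sum_a\av{E_a^2}\sim\av{E_3^2}\sim(1+D^{(3)})/\nu$.
\end{proof}

At $q=-x$ we have $\Dq^2S=-x(1-12x+36x^2-112x^3+\cdots)$. The series in brackets is strictly decreasing on $[0,0.11]$, and has a simple zero at
$$\Lambda=0.1076539\ldots$$
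On the same interval $S>-0.08$. Let $0<v\le1$. As $q$ goes from $0$ to $-\Lambda$, the function $z$ increases to a non-degenerate maximum $z_c(v)$. So $z_c(v)$ is the radius of convergence of $D$, and the analogue of \eqref{eq:generic} holds. In particular $D'(z_c)$ is finite and $D''(z_c)$ is infinite.

Integrating \eqref{eq:pairs} gives explicit series in $q$:
$$z^2(1+D^{(3)})=-2\int_0^qS\,dz,\qquad z^2(1+D/3)=2\int_0^q\Big(\int_0^qz\,\frac{dq}q\Big)dz.$$
Summing them at $q=-\Lambda$ we find
\begin{equation}\label{eq:num}
\begin{aligned}
z_c&\approx0.0496577-0.0176006\,v,\\
z_c^2(1+D^{(3)})&\approx0.0029334-0.0014861\,v,\\
z_c^2(1+D/3)&\approx0.0029334-0.0018384\,v+0.0002072\,v^2.
\end{aligned}
\end{equation}
These are polynomials in $v$ of the degrees shown. Only their coefficients are rounded.

\begin{table}[h]
\centering
\begin{tabular}{c|rrrrr}
\toprule
$n$&1&2&3&4&5\\
\midrule
maps&4&32&336&4096&54912\\
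with one matching&6&54&648&9072&139968\\
with two matchings, $Q_n(0)$&12&144&2304&42840&875016\\
\bottomrule
\end{tabular}
\caption{Rooted cubic planar maps with $2n$ vertices. The first three entries of the last row can be recomputed from \eqref{eq:maps}, using only the triple edge, $K_4$ and the prism.}
\end{table}

\subsection{Networks}

We use the decomposition of cubic maps and graphs into loop, series, parallel and polyhedral parts \cite{BKLM,NRR20,NRR}. It carries over to pairs of matchings because the two edges of a $2$-edge cut have the same value, and a bridge has value $0$.

Let $B_a(Z,V)$ count rooted $3$-edge-connected cubic maps, the triple edge included, with a pair of matchings and a root of value $a$. Here $Z$ marks half the number of vertices and $V$ marks common edges. It is a series in $Z$ and $ZV$ with non-negative coefficients. The index $a$ takes the values $0,1,3$, since $1$ and $2$ are symmetric.

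Let $d_a-1$ count maps whose root has value $a$ and is not a bridge. Thus
\begin{equation}\label{eq:da}
d_1=1+D^{(1)},\qquad d_3=1+D^{(3)},\qquad d_0=1+D^{(0)}-vzd_3^2.
\end{equation}
A map counted by $d_a-1$ is a non-empty sequence of loop, parallel and polyhedral parts. Hence
\begin{equation}\label{eq:maps}
d_0=1+B_0,\qquad d_1=1+B_1,\qquad d_3=1+B_3+2vzd_3^2,
\end{equation}
where the $B_a$ are evaluated at $Z=zd_1^2d_3$ and $V=vd_0d_3/d_1^2$.

For labelled bridgeless graphs we set the weight of common edges to $1$, and let $x$ mark half the number of vertices. Let $h_a-1$ be the exponential generating function of networks with a root of value $a$. There are no loops, and Whitney's theorem divides the polyhedral terms by $2$. The parallel parts contribute $\frac x2\sum(h_bh_c-1)$, summed over the ordered pairs of values $(b,c)$ that can meet $a$ at a vertex. The number of such pairs is $2\epsilon_a$, where $(\epsilon_0,\epsilon_1,\epsilon_3)=(\frac12,1,2)$. Therefore
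\begin{equation}\label{eq:graphs}
h_a=1+\tfrac12B_a(Z,V)-\epsilon_axh_a,\qquad Z=xh_1^2h_3,\qquad V=h_0h_3/h_1^2.
\end{equation}
The negative term cancels against the triple edge, so the system has non-negative coefficients in $x$ and the $h_a-1$.

Now remove the networks whose root is a double edge. We find that bridgeless cubic planar graphs with a pair of matchings and a directed root edge are counted by
\begin{equation}\label{eq:rooted}
(1-x)(h_0-1)+(2-4x)(h_1-1)+(1-4x)(h_3-1).
\end{equation}

\begin{lemma}\label{le:graphs}
The series $h_a$ are analytic on the disc $|x|\le\sigma$ except possibly at $\sigma$, where $\sigma\approx0.05969$. Near $\sigma$ they are analytic in $\sqrt{1-x/\sigma}$, with no linear term. Their coefficients of $(1-x/\sigma)^{3/2}$ are non-negative and not all zero.
\end{lemma}

\begin{proof}
\emph{A solution on the critical curve.} For $z=z_c(v)$, equations \eqref{eq:reroot} and \eqref{eq:num}--\eqref{eq:maps} determine $Z$, $V$ and the $B_a$ as functions of $v$. Put $h_a=(1+B_a/2)/(1+\epsilon_ax)$, and let $x$ be the smallest positive root of $Z=xh_1^2h_3$. For $0.87\le v\le0.88$ one finds $0.0594<x<0.0598$, $h_a>1$ and $2vzd_3^2<1$. At the endpoints the values are as follows, with $B_3=B_1+2B_0$.
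$$\begin{array}{c|cccccc}
v&Z&B_0&B_1&x&V&h_0h_3/h_1^2\\\hline
0.87&0.0618&0.0691&0.1370&0.05979&1.001&1.004\\
0.88&0.0614&0.0698&0.1362&0.05941&1.015&1.006
\end{array}$$
So the last two columns agree at some $v_0\approx0.8726$. This gives a solution $(\sigma,h^*)$ of \eqref{eq:graphs}. We call the corresponding point $(Z,V)$ the \emph{corner}.

\emph{Stability.} At $(z_c(v_0),v_0)$ the numbers $\ell_a=z\,\partial_z\log d_a$ are finite and positive. Differentiating \eqref{eq:maps} shows that the Jacobian of this system has spectral radius less than $1$. It also shows that
$$d_a\ell_a>\sum_bJ_{ab}\ell_b,\qquad J_{ab}=d_b\,\frac{\partial B_a}{\partial d_b}.$$
In particular $J$ is finite, and it depends only on the corner. In logarithmic coordinates, the Jacobian of $h_a=(1+B_a/2)/(1+\epsilon_a\sigma)$ at $h^*$ is $J_{ab}/(2+B_a)$. Since $2+B_a>d_a$, its spectral radius is less than $1$. The same then holds for the Jacobian of the positive system \eqref{eq:graphs}.

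The power series solution of a positive system is its least solution. By convexity, a solution at which the spectral radius is less than $1$ is the least one. Hence $h_a(\sigma)=h_a^*$, and the $h_a'(\sigma)$ are finite and positive. If $|x|\le\sigma$ and $x\ne\sigma$, then $|h_a(x)|<h_a(\sigma)$, because the coefficients of $x^2$ and $x^3$ are positive. So the implicit function theorem applies at $x$.

\emph{Local expansion.} Put $\varepsilon=\sqrt{z_c(v)-z}$. By Lemma \ref{le:pairs} and the integrated form of \eqref{eq:pairs}, the quantities $d_a$, $Z$, $V$ and $B_a$ are analytic in $(\varepsilon,v)$ near $(0,v_0)$, with no term linear in $\varepsilon$.

Consider the quadrant in which $Z$ and $ZV$ are at most their values at the corner. There the $B_a$ are continuously differentiable. Equations \eqref{eq:maps}, in which $vzd_3^2=ZV/d_0$, express $(z,v)$ as a function of $(Z,V)$. Near the corner, the remark on least solutions shows that this function inverts $(z,v)\mapsto(Z,V)$ and that $z\le z_c(v)$. So $\varepsilon^2$ is non-negative on the quadrant, vanishes at the corner, and has a non-zero gradient there.

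As $x$ increases to $\sigma$, both $Z=xh_1^2h_3$ and $ZV=xh_0h_3^2$ increase at a positive rate. Hence $\varepsilon^2$ decreases at a non-zero rate.

Now view the last two equations of \eqref{eq:graphs} as analytic equations in $(\varepsilon,v,x)$. By stability, their linearization in $(\varepsilon^2,v,x)$ has rank two. We have just seen that its kernel has a non-zero component along $\varepsilon^2$. So $v$ and $x$ are analytic functions of $\varepsilon$, with $x=\sigma-b\varepsilon^2+O(\varepsilon^3)$ and $b>0$. This gives the stated form of the $h_a$.

The coefficients of $(1-x/\sigma)^{3/2}$ are non-negative because $h_a''\ge0$. If they all vanished, the $h_a''(\sigma)$ would be finite. Then the $B_a$ would have finite second derivatives at the corner. Differentiating \eqref{eq:maps} twice would give $D''(z_c(v_0))<\infty$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

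\paragraph{Proof of Theorem \ref{th:exact}.}
Let $\nu>0$, and put $a=-2/\beta$ and $z=t/\nu$. By \eqref{eq:ising}, \eqref{eq:F}, \eqref{eq:C} and \eqref{eq:Pi}, the system \eqref{eq:system} consists of the two equations in the statement. By \eqref{eq:special} and \eqref{eq:logq}, the coefficient of $z^n$ in $\log(q/z)$ is $(n+1)(n+2)Q_n(\nu)/(6n)$. By Lagrange inversion it is also $\frac1n[q^n](q/z(q))^n$. For $\nu=0$, use Lemma \ref{le:pairs} with $v=1$. \qed

\paragraph{Proof of Theorem \ref{th:asymp}.}
For $\nu=1$ we have $I_M=2^{n+1}$. The result then follows from the number of rooted cubic maps, which is asymptotically $\sqrt{6/\pi}\,n^{-5/2}(12\sqrt3)^n$; see \cite{MNS,NRR}.

For other $\nu>0$, the series \eqref{eq:logq} converges at $t_c$, since $|q|<1$ for $t<t_c$. By Lemma \ref{le:aper}, $t_c$ is the only dominant singularity. Apply the transfer theorem to \eqref{eq:tq}, using \eqref{eq:generic} for $\nu\ne\nu_c$, and \eqref{eq:tc} and \eqref{eq:critical} for $\nu=\nu_c$. Finally put $z_c=t_c/\nu$. For $\nu=0$ argue in the same way with Lemma \ref{le:pairs}. \qed

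\paragraph{Proof of Theorem \ref{th:var}.}
For maps, let $z_c=z_c(1)\approx0.032057$, and let $b\approx0.006741$ be the value of $-\Dq^2z$ at $q=-\Lambda$. Then $z\,(d/dz)\log(-q)\sim\sqrt{z_c/2b}\,(1-z/z_c)^{-1/2}$, so
$$Q_n(0)\sim6\sqrt{\frac{z_c}{2\pi b}}\;n^{-5/2}z_c^{-n}.$$
Dividing by the number of maps, we obtain the second moment, with $c=\sqrt{3z_c/b}$ and $\lambda=1/(12\sqrt3\,z_c)$. The squared mean is of order $(4/3)^n$ \cite{NRR}, which is negligible.

For graphs, the three polynomial factors in \eqref{eq:rooted} are positive at $\sigma$. Apply Lemma \ref{le:graphs} and the transfer theorem, and divide by the $6n$ choices of a root. The number of labelled bridgeless cubic planar graphs with $2n$ vertices and a pair of matchings is then asymptotic to a positive constant times $n^{-7/2}\sigma^{-n}(2n)!$.

Without matchings, or with a single one, the same estimate holds with $\sigma$ replaced by $\rho_b^2$ or $\sigma_b^2$. Here $\rho_b\approx0.319523$ and $\sigma_b\approx0.27980$ are the constants of \cite[Section 5]{NRR}. Hence $\ex(X_n^2)\sim c\lambda^n$ with $\lambda=\rho_b^2/\sigma$. Since $\sigma<0.0598$, we have $\lambda>1.707>(\rho_b/\sigma_b)^4$. So the squared mean is again negligible. \qed

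\section{Concluding remarks}

The analysis of the ferromagnetic case and of the critical point used only that $\mu>0$ and $\alpha>\pi/4$. It therefore applies to the Ashkin--Teller model whenever $w_0>1>w_3$ and $w_0^{-1}+w_3^{-1}>2$. In that range the factor $(n\log n)^{-2}$ occurs exactly on the curve $-c_0/\mu^2=\frac13+\pi^2/(6\alpha^2)$.

Lemma \ref{le:pairs} shows a second kind of transition. At $v=-1/(12S(-\Lambda))\approx1.082$ the two factors of $\Dq z$ vanish together, and the subexponential factor of $D_n(v)$ becomes $n^{-7/3}$. Two independent matchings, which correspond to $v=1$, are thus close to a critical point with the exponent of a single Ising model. At the other end, $v=0$ counts three-edge-colourings. There \eqref{eq:num} gives $0.9843$ colourings per vertex, in agreement with \cite{K3}.

Our method stops at two copies. It relies on the fact that the edges of values $1$ and $2$ form disjoint cycles, which can be eliminated. With three copies the corresponding edges branch. The third moment, which corresponds to central charge $3/2$, remains open.

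\end{document}
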